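\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\He}{He}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Kb}{\bar K}
\newcommand{\algo}[1]{\begin{center}\fbox{\begin{minipage}{0.93\textwidth}#1\end{minipage}}\end{center}}

\title{TECOP: polynomial-time variable clustering\\ at the low-degree threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
\begin{small}
In a $G$-latent model, each of $p$ observed variables is a noisy copy of one of $K$ latent variables. The goal is to find, from $n$ independent observations, which variables share a generator. When $K$ is large, the PECOK estimator of Bunea, Giraud, Royer and Verzelen is guaranteed to succeed only at a separation far above the minimax one. We construct a polynomial-time procedure, based on tensor compression and pruning (TECOP), that recovers the partition exactly at a separation which, up to logarithmic factors, low-degree polynomials cannot improve. The result covers all relative sizes of $n$, $p$ and $K$, every latent covariance, and unknown unequal noise variances. For Gaussian mixtures with arbitrary centers, it proves two conjectures of Carpentier and Verzelen. In particular, $K^3n$ points in dimension $n$ suffice to recover $K$ balanced groups in polynomial time at a polylogarithmic separation.
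\end{small}

\section{Introduction}

Variable clustering aims at partitioning the coordinates of a random vector $X=(X_1,\ldots,X_p)$, given $n$ independent copies of it. In the $G$-latent model studied by Bunea et al.\ \cite{pecok}, the target is a partition $G^*=\{G_1,\ldots,G_K\}$ of $\{1,\ldots,p\}$ such that
\begin{equation}\label{eq:model}
X_a=Z_k+E_a\qquad\text{for all } a\in G_k .
\end{equation}
The vectors $Z\sim N(0,C^*)$ and $E\sim N(0,\Gamma)$ are independent, and $\Gamma$ is diagonal. The difficulty of the problem is measured by
\[
\Delta(C^*)=\min_{j<k}\E\big[(Z_j-Z_k)^2\big],\qquad\text{or by its rescaling}\qquad \mathsf{S}=\frac{n\,\Delta(C^*)}{|\Gamma|_\infty}.
\]

Suppose for the moment that all groups have size $m=p/K$. The main theorem of \cite{pecok} states that the semidefinite program PECOK recovers $G^*$ when
\begin{equation}\label{eq:pecok}
\mathsf S\gtrsim \sqrt{n(K\vee\log p)/m}+(K\vee\log p).
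\end{equation}
The minimax threshold is $\sqrt{n\log(p)/m}+\log p$, see \cite{pecok,aos}. For large $K$, these papers leave open what can be achieved in polynomial time.

Given the latent variables, the columns of the data matrix are $p$ points of a Gaussian mixture in $\R^n$. Later work has mostly used this language, with a common noise variance, and we translate it into our notation. Even, Giraud and Verzelen \cite{egv24,egv25}, building on \cite{vw}, showed that spectral and distance methods succeed when, up to logarithmic factors,
\begin{equation}\label{eq:spectral}
\mathsf S\gtrsim \sqrt n\wedge\big(\sqrt{nK/m}\vee\sqrt K\big).
\end{equation}
They also showed that low-degree polynomials do no better when $n\geq m$. At the other extreme, Li and Liu \cite{liliu} reach a polylogarithmic separation when $p\geq (nK)^c$ for a large unspecified $c$; see also \cite{dk24}. In between, \eqref{eq:spectral} is to our knowledge the best guarantee for arbitrary centers.

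Carpentier and Verzelen \cite{cv1,cv2,cv3} proved low-degree lower bounds in this intermediate range, and upper bounds for orthogonal and for Gaussian centers. They made two conjectures about arbitrary centers. The first \cite[Conjecture 1]{cv1} is that, for $n\geq K$, polynomial-time recovery is possible when, up to logarithmic factors,
\begin{equation}\label{eq:cv}
\mathsf S\gtrsim 1+\sqrt n\wedge\big(\sqrt{nK^2/p}+K/p^{1/4}\big).
\end{equation}
The second \cite{cv3} is that, for $K>n$, a subpolynomial separation suffices once $p\geq K^3n$.

\subsection{Our contribution}

Let $m$ now be the size of the smallest group. Set $\Kb=p/m$, $\kappa=1\wedge(p/m^2)$ and
\begin{equation}\label{eq:psi}
\Psi=\sup_{s\geq1}\ \kappa^{1/(2s)}\sqrt{n\wedge \Kb^{1/(s-1)}},
\end{equation}
where $s$ runs over the integers and $\Kb^{1/0}=\infty$. Letting $s\to\infty$ shows that $\Psi\geq1$.

\begin{itemize}
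\item[(i)] {\bf Perfect recovery in polynomial time.} Theorem \ref{thm:main} shows that TECOP recovers $G^*$ when $\mathsf S\geq(\log p)^{80}\,\Psi$, and also under the condition of PECOK. Its only input is the data. The gain is polynomial. For instance, if $n=K$ and all groups have size $m=K^\alpha$ with $1\leq\alpha\leq3$, the required values of $\mathsf S$ are, up to logarithmic factors,
\[
K\ \text{ for \eqref{eq:pecok}},\qquad K^{1/2}\ \text{ for \eqref{eq:spectral}},\qquad K^{(3-\alpha)/4}\ \text{ for TECOP}.
\]
\item[(ii)] {\bf Gaussian mixtures with arbitrary centers.} Corollary \ref{cor:gmm} gives the same guarantee for mixtures and proves both conjectures above.
\item[(iii)] {\bf Optimality.} Theorem \ref{thm:lower} shows that low-degree polynomials fail below $\Psi$, up to logarithmic factors. A lower bound for a closely related prior is already in \cite{cv3}. We give a short proof so that the comparison is self-contained.
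\end{itemize}

\paragraph{Remark.} Several ideas come from earlier work. Representing a subspace of high-order tensors by iterated projections, and using it to find a direction that splits the sample, is due to Li and Liu \cite{liliu}. Our truncations are a form of the filtering used in robust estimation \cite{dks}. Our duplication of random signs is a variant of Bernoulli cloning \cite{bbh}. Lemma \ref{lem:head} is an operator version of the split into heavy and light parts used for joins \cite{nprr} and for covers of varieties \cite{dk20}. The work here is to carry out the iteration with no polynomial loss in sample size, for every geometry of the centers. The exponent $80$ is not optimized, and the running time is a polynomial of large degree.

\subsection{Organization of the paper}

Section \ref{sec:model} fixes the assumptions and notation. Section \ref{sec:algo} describes TECOP and states the main theorem. Section \ref{sec:gmm} treats Gaussian mixtures, and Section \ref{sec:lower} gives the lower bound. The proofs are in Section \ref{sec:proofs}. The deviation inequalities they use are in the Appendix.

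\section{The $G$-latent variable model}\label{sec:model}

\subsection{Model and known results}

We observe an $n\times p$ matrix $\bX$ whose rows are independent copies of \eqref{eq:model}. As in \cite{pecok}, the diagonal of $\Gamma\neq0$ is constant on each group. We assume that $m\geq3$ and that $\log p\leq c_1n$ for a small numerical constant $c_1$. Two results of \cite{pecok} are used. Each holds with probability at least $1-c/p$.

\begin{itemize}
\item[(F1)] \cite[Proposition 4]{pecok} A polynomial-time estimator $\widehat\Gamma$ satisfies $|\widehat\Gamma-\Gamma|_\infty\lesssim|\Gamma|_\infty\sqrt{\log(p)/n}$.
\item[(F2)] \cite[Corollary 3]{pecok} The adaptive version of PECOK, which does not use $K$, recovers $G^*$ if $\mathsf S\geq c\,\Psi_0$, where
\[
\Psi_0=\sqrt{n\log(p)/m}+\sqrt{np}/m+\log p+p/m .
\]
\end{itemize}

\subsection{Notation}

The Euclidean, supremum and operator norms are $|\cdot|_2$, $|\cdot|_\infty$ and $\|\cdot\|_{op}$. The orthogonal projector onto $V$ is $P_V$. The letter $c$ and the symbol $\lesssim$ refer to numerical constants. We put
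\[
\ell=\log p,\qquad \Lambda=\ell^5,\qquad t=\lceil \ell/\log\Lambda\rceil,\qquad d=\lfloor n/\ell^4\rfloor ,
\]
so that $p\leq\Lambda^t\leq\Lambda p$. A \emph{block} is a set of $d$ rows of $\bX$, and distinct blocks are disjoint.

Let $k(a)$ be the group of $a$. The restriction of column $a$ to a set $I$ of rows is written $X^I_a=\mu^I_a+E^I_a$, following \eqref{eq:model}. We drop $I$ when it is clear. We view $\zeta_a=\sqrt d\,Z_{k(a)}$ as a point of the Hilbert space $L^2$, with norm $\|\cdot\|$. For $S\subset[p]$, the averages over $S$ are written $X_S^I$, $\mu^I_S$ and $\zeta_S$.

We assume that $p$ exceeds a large numerical constant, since a probability bound $1-c/p$ is void otherwise. An event holds \emph{w.h.p.}\ if its probability is at least $1-p^{-c}$, where $c$ can be made arbitrarily large by adjusting the other constants. We only intersect polynomially many such events. Running times refer to real arithmetic, with eigendecompositions and semidefinite programs of polynomial size counted as polynomial-time operations.

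\section{Perfect clustering with TECOP}\label{sec:algo}

\subsection{Separating two variables}

TECOP starts from the complete graph on $[p]$ and deletes edges. A \emph{density matrix} is a positive semidefinite matrix $\rho$ of trace one, and we write $|v|_\rho^2=v^\top\rho v\leq|v|_2^2$. Fix a large constant $c_0$. We say that $\rho$ \emph{separates $a$ from $b$ on $I$} if $|X_a^I-X_b^I|_\rho^2>c_0\ell$.

Suppose that $\rho$ has rank at most $p$ and is independent of $(E_a^I,E_b^I)$. A union bound over its eigenvectors gives $|E_a^I-E_b^I|^2_\rho\leq c_0\ell$ w.h.p. On this event,
\begin{equation}\label{eq:test}
\text{$\rho$ does not separate $a$ from $b$ if $k(a)=k(b)$, and it does if $|\mu^I_a-\mu^I_b|^2_\rho>4c_0\ell$.}
\end{equation}
Useless matrices therefore do no harm. It suffices to produce a list of polynomial length that contains a useful one.

\subsection{Finding a useful matrix by tensor compression}

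The next proposition is the core of the paper. We state it for random signs, because the variance of a sign is determined by its mean. This removes the unknown noise variances from the problem.

\begin{prp}\label{prp:list}
Assume $\ell^{50}\leq n\leq m$ and $p\leq m^2$. Let $x_b=(x_b^1,\ldots,x_b^t)\in(\{-1,1\}^d)^t$ be at most $p$ random vectors, all of whose coordinates are independent, with means in $[-h,h]$ for some $h\leq1$. Suppose that at least $m/10$ of these vectors have the same mean $(\bar\nu^1,\ldots,\bar\nu^t)$ and that, for some $R>0$,
\[
\min_i|\bar\nu^i|_2\geq 2R,\qquad R^2\geq\Lambda^{14}\Psi,\qquad 1+dh^2\leq\Lambda R^2 .
\]
There is a polynomial-time algorithm {\sc List}, with input $(x_b)$, $h$, $n$, $p$, $m$, that returns a list of pairs $(i,\rho)$ with $\rho$ a density matrix. W.h.p., one of these pairs satisfies $|\bar\nu^i|^2_\rho\geq\Lambda/4$.
\end{prp}

The algorithm is constructed in Section \ref{sec:prooflist}. It follows the tensor $\bar\nu^1\otimes\cdots\otimes\bar\nu^j$ as $j$ grows, keeping a subspace of dimension roughly $\Kb$ that captures part of it. Let $s$ be such that $n^{s-1}\leq\Kb<n^s$. The first subspace comes from a principal component analysis in dimension $d^s$. Each later one comes from a principal component analysis in dimension roughly $\Kb^{1+1/s}$. These two steps account for the terms $s$ and $s+1$ in \eqref{eq:psi}.

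\subsection{Locating a variable}

We use the following construction twice. Let $P_0$ be an orthogonal projector and $\lambda>0$. Given $P_k$ of rank $D_k\geq1$ and at most $N$ vectors $v$, form
\[
\widehat A_k=\sum_v P_kvv^\top P_k\,\mathbf 1\{|P_kv|_2^2\leq\lambda D_k\}.
\]
Let $P_{k+1}$ project onto the $\lfloor D_k/2\rfloor$ leading eigenvectors of $\widehat A_k$ within the range of $P_k$. Stop when the rank is zero. We call this \emph{halving at level $\lambda$}. It takes at most $1+\log_2D_0$ steps.

Write $Q_k=P_k-P_{k+1}$. For any positive semidefinite $A$ supported on the range of $P_0$, we have
\begin{equation}\label{eq:halving}
\|Q_k\widehat A_kQ_k\|_{op}\leq 2N\lambda\qquad\text{and}\qquad \|A\|_{op}\leq\sum_k\|Q_kAQ_k\|_{op}.
\end{equation}
The first bound holds because $\tr\widehat A_k\leq N\lambda D_k$, and the second because $A=\sum_kA^{1/2}Q_kA^{1/2}$.

\algo{{\bf {\sc Locate}$(a,S,\tau)$}, for $S\subset[p]\setminus\{a\}$. Perform $\lceil4\ell\rceil$ rounds of the following, each with $t+1$ new blocks $I_0,\ldots,I_t$.
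\begin{enumerate}
\item On $I_0$, apply halving at level $4\ell^3$, starting from the identity and using at each step all vectors $X_b-X_{b'}$ with $b,b'\in S$. Let
\[S'=\{b\in S:\ |P_k(X_b-X_a)|_2^2\leq\ell^3D_k\text{ for all }k\}.\]
\item Split $S'$ at random into $S_1,S_2,S_3$, with sizes differing by at most one. Record $S_1$, and let $\theta^i=X^{I_i}_{S_1}$.
\item For $b\in S_2$, let $x^i_b$ be the vector of signs of $X_b^{I_i}-\theta^i+U_b^i$, where all entries of the $U_b^i$ are independent and uniform on $[-\ell,\ell]$. Run {\sc List} with $h=\tau/\sqrt d$ and with every candidate value of $m$ in $[n,p]$.
\item Remove from $S'$ each $b\in S_3$ that some listed $(i,\rho)$ separates from $a$ on $I_i$. The result is the new $S$.
\end{enumerate}}

\begin{prp}\label{prp:locate}
Assume $\ell^{50}\leq n\leq m$, $p\leq m^2$, $|\Gamma|_\infty\leq1$ and $\ell^{73}\Psi\leq\tau^2\leq\sqrt d/\ell$. Let $S$ be independent of the blocks used. Suppose that $S$ contains $G_{k(a)}\setminus\{a\}$ and that $\|\zeta_b-\zeta_a\|\leq\tau$ for all $b\in S$. Then, w.h.p., some recorded set $S_1$ satisfies $|S_1|\geq m/7$ and $\|\zeta_{S_1}-\zeta_a\|\leq\tau/16$.
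\end{prp}

\subsection{Perfect clustering}

To \emph{test an edge $\{a,b\}$ with two sets $A,B$ on $I$}, compute $v=X^I_{A\setminus\{a,b\}}-X^I_{B\setminus\{a,b\}}$, and delete the edge if $vv^\top/|v|_2^2$ separates $a$ from $b$ on $I$. Any operation that involves an empty average or a division by zero is skipped.

\algo{{\bf TECOP algorithm} ({\bf TE}nsor {\bf CO}mpression and {\bf P}runing). Start from the complete graph on $[p]$.
\begin{enumerate}
\item Compute $\widehat\Gamma$ from the first $n_0=\lceil n/2\rceil$ rows, and rescale all data so that $|\widehat\Gamma|_\infty=1/2$. On these rows, for each pair $\{a,b\}$, let $\Pi_r$ project onto the $r$ leading eigenvectors of $\sum_{b'\neq a,b}X_{b'}X_{b'}^\top$. Delete $\{a,b\}$ if, for some $r\in[n_0\wedge p]\cup\{n_0\}$,
\[|\Pi_r(X_a-X_b)|_2^2-r(\widehat\Gamma_{aa}+\widehat\Gamma_{bb})>c_0(\sqrt{r\ell}+\ell).\]
\item If $\ell^{50}\leq n\leq p$, do the following for $q=0,\ldots,\lceil\ell\rceil$, with $\tau^2=4^{-q}\sqrt d/\ell$ and new blocks from the last $n-n_0$ rows. For each $a$, run {\sc Locate}$(a,S,\tau)$ with $S$ the set of neighbors of $a$, all $a$ sharing the same blocks. Then, on one more block, test each edge $\{a,b\}$ with every set recorded for $a$ and every set recorded for $b$.
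\item Run adaptive PECOK on the first $n_0$ rows. On the last $n-n_0$ rows, test each edge $\{a,b\}$ with the estimated groups of $a$ and $b$.
\item Return the partition $\widehat G$ into connected components.
\end{enumerate}}

Step 2 uses $O(\ell^3)$ blocks, so enough rows are available.

\begin{thm}\label{thm:main}
There are numerical constants $c_1,c_2,c_3>0$ with the following property. Assume $m\geq3$ and $\log p\leq c_1n$. TECOP runs in time polynomial in $n$ and $p$. If
\begin{equation}\label{eq:main}
\Delta(C^*)\geq\frac{|\Gamma|_\infty}{n}\,\min\big\{(\log p)^{80}\,\Psi,\ c_2\Psi_0\big\},
\end{equation}
then $\widehat G=G^*$ with probability at least $1-c_3/p$.
\end{thm}

The rate has two simple upper bounds. For $s\geq2$ we have $(n\wedge\Kb^{1/(s-1)})^s\leq\Kb(n\wedge\Kb)$, and hence
\begin{equation}\label{eq:simple}
\Psi\leq1\vee\Big[\sqrt n\wedge\Big(\sqrt{n\Kb^2/p}\ \vee\ \Kb/p^{1/4}\Big)\Big],\qquad\text{and}\qquad \Psi=1\ \text{ if }p\geq\Kb^3n .
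\end{equation}
When $\Psi=1$, TECOP is minimax optimal up to logarithmic factors, however large $K$ is.

\section{Extension to Gaussian mixtures}\label{sec:gmm}

Let $Y_b\sim N(\theta_{k(b)},I_n)$, $b\in[p]$, be independent, with arbitrary centers $\theta_1,\ldots,\theta_K$. This model reduces to \eqref{eq:model}. Draw an $n\times n$ matrix $O$ with independent $N(0,1/(9n))$ entries. The matrix with columns $O\theta_{k(b)}+E_b$, where the $E_b$ are independent standard Gaussian vectors, follows \eqref{eq:model} with
\[
\Gamma=I,\qquad C^*_{jk}=\frac{\langle\theta_j,\theta_k\rangle}{9n},\qquad \mathsf S=\frac19\min_{j<k}|\theta_j-\theta_k|_2^2 .
\]
The event $\|O\|_{op}\leq1$ has probability at least $1-e^{-n/2}$. Given such an $O$, these columns have the same law as
\begin{equation}\label{eq:reduction}
OY_b+(I-OO^\top)^{1/2}E_b ,
\end{equation}
which we can simulate.

\begin{cor}\label{cor:gmm}
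If $\min_{j<k}|\theta_j-\theta_k|_2^2\geq9(\log p)^{80}\Psi$, a polynomial-time algorithm recovers the partition from $Y_1,\ldots,Y_p$ with probability at least $1-c/p$.
\end{cor}

When $m\geq3$ and $\ell\leq c_1n$, this is Theorem \ref{thm:main} applied to \eqref{eq:reduction}. Otherwise $\sqrt{n\ell}+\ell\lesssim\ell\Psi$, and by \eqref{eq:chi} it suffices to compare each $|Y_a-Y_b|_2^2$ with $2n+c(\sqrt{n\ell}+\ell)$.

For balanced groups, $\Kb$ is of order $K$. By \eqref{eq:simple}, Corollary \ref{cor:gmm} then proves conjecture \eqref{eq:cv}. It also proves the conjecture of \cite{cv3}, with a separation polylogarithmic in $p$.

\section{Low-degree lower bound}\label{sec:lower}

In this section and in its proof, $d\leq n$ and $h$ are free parameters, and $\Kb$ and $m\geq2$ are integers with $p=\Kb m$. Let $k:[p]\to[\Kb]$ be a uniformly random assignment to $\Kb$ classes of size $m$. Independently, let $u_1,\ldots,u_{\Kb}$ be i.i.d.\ uniform on $\{-1,1\}^d\times\{0\}^{n-d}$, and let $\epsilon_1,\ldots,\epsilon_p$ be i.i.d.\ uniform signs. We observe
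\[
Y_b=h\,\epsilon_b\,u_{k(b)}+W_b,
\]
where the $W_b$ are independent $N(0,I_n)$. This is a mixture with $2\Kb$ groups of mean size $m/2$. Following \cite{sw22}, we ask how well a polynomial can estimate $x=\mathbf 1\{k(1)=k(2),\ \epsilon_1=\epsilon_2\}$.

\begin{thm}\label{thm:lower}
There are numerical constants $c,c'>0$ with the following property. Let $D\geq2$ and $s\geq1$ be integers, and $\vartheta=cD^{-6}$. If
\[
\Kb\geq(D+2)\vee(d/\vartheta^2)^{s-1}\qquad\text{and}\qquad h^2d\leq\vartheta\,\kappa^{1/(2s)}\sqrt d,
\]
then every polynomial $f$ of degree at most $D$ satisfies $\E(f(Y)-x)^2\geq(1-c'/\Kb)\,\E x^2$.
\end{thm}

For large $\Kb$, such polynomials are thus hardly better than the constant zero. The map \eqref{eq:reduction} is affine in $Y$, so the bound carries over to the associated $G$-latent model, with an extra factor $1-e^{-n/2}$.

To compare with Theorem \ref{thm:main}, take $D=\lceil\ell^2\rceil$, an $s$ that attains \eqref{eq:psi} within a factor $2$, $d=\lfloor n\wedge\vartheta^2\Kb^{1/(s-1)}\rfloor$, and the largest admissible $h$. If $\Psi$ and $\Kb$ exceed a suitable power of $\ell$, the theorem applies and $d\geq\ell^2$. By Hoeffding's inequality, the squared separation is then w.h.p.\ at least $h^2d\geq\Psi/\ell^{c}$. In the remaining cases, $\Psi$ exceeds the minimax lower bound of \cite[Theorem 3]{pecok} by at most a power of $\ell$.

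Hence $\Psi$ is the worst-case threshold, up to logarithmic factors, in the sense of low-degree polynomials. As usual, this is evidence of hardness for general algorithms and not a proof of it.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prp:list}}\label{sec:prooflist}

Let $G$ be the set of indices $b$ with mean $\bar\nu$. Call $(i,\rho)$ a \emph{witness} if $|\bar\nu^i|_\rho^2\geq\Lambda/4$.

\paragraph{Two copies of each sign.} Independently for each coordinate $x$ of the data, set $(y,y')=(x,x)$ with probability $(1+h^2)/2$. Otherwise set $(y,y')=(w,-w)$ for a new uniform sign $w$. Then
\[
\E y=\E y'=\tfrac{1+h^2}2\,\E x\in[-h,h],\qquad \E yy'=h^2 .
\]
These three moments determine the law of a pair of signs. We may therefore assume that there is a variable $\xi\in\{-h,h\}$ given which $y$ and $y'$ are independent with mean $\xi$. This defines vectors $y_b,y_b',\xi_b$. For $b\in G$, the mean $\nu=\frac{1+h^2}{2}\bar\nu$ of $y_b$ satisfies $|\nu^i|_2\geq R$ and $|\nu^i|_\rho\leq|\bar\nu^i|_\rho$.

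For $J\subset[t]$, let $\cH_J=\bigotimes_{i\in J}\R^d$ and $y_J=\bigotimes_{i\in J}y^i$, with $\cH_\emptyset=\R$. Define $\nu_J$ likewise, and put $u^i=\nu^i/|\nu^i|_2$ and $u_J=\nu_J/|\nu_J|_2$. An operator on some of the factors acts as the identity on the others. The partial trace over factor $i$ is $\tr_i$.

\paragraph{Batches.} The algorithm reads the data in at most $\ell^2$ batches. Each unread index enters the next batch independently with probability $\beta=1/(2\ell^2)$. An index stays unread until the end with probability at least $1/2$. So w.h.p.\ at least $m/40$ indices of $G$ are unread at all times. We put $m_0=\beta m/40$.

\begin{lem}\label{lem:compress}
Let $|J|=j\geq1$ and let $r\geq1$ be an integer. Let $W\subset\cH_J$ be a subspace, determined by earlier batches, with $\dim W\leq D\leq p^{11}$. From $O(\ell)$ new batches one can construct a list of pairs and a subspace $V\subset W$ with $\dim V\leq r$. W.h.p., either the list contains a witness, or
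\begin{align}
|(P_W-P_V)u_J|_2^2&\leq\Lambda^{2j}\Big(\frac{\Kb}{r}+\frac{\sqrt{D(p+D)}}{mR^{2j}}\Big)+\frac\Lambda m,\label{eq:ca}\\
|P_Wu_J|_2^2&\leq\frac{2\Lambda^jD}{R^{2j}}+\frac\Lambda m.\label{eq:cb}
\end{align}
\end{lem}

The second lemma is deterministic. It allows us to add a tensor factor while multiplying the dimension by roughly $r^{1/s}$ instead of $d$.

\begin{lem}\label{lem:head}
Let $1\leq s<t$. For each $J\subset[t]$ of size $s$, let $V_J\subset\cH_J$ have dimension at most $r$. For each $H\subset[t]$ with $|H|<s$, one can construct from the $V_J$ orthogonal projectors $L$ on $\cH_H$ and $T_i\preccurlyeq L$ on $\cH_{H\cup\{i\}}$, $i\notin H$, such that
\begin{equation}\label{eq:degree}
\tr_iT_i\preccurlyeq 2t\,r^{1/s}\Lambda^{2s}\,I .
\end{equation}
If $\dist(u_J,V_J)\leq\Lambda^{-s}$ for all these $J$, then for some $H$, with $\varepsilon=\Lambda^{-|H|-1}$,
\begin{equation}\label{eq:head}
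|Lu_H|_2\geq\Lambda\varepsilon\qquad\text{and}\qquad|(I-T_i)(Lu_H\otimes u^i)|_2\leq2\varepsilon\quad\text{for all }i\notin H .
\end{equation}
\end{lem}

Both lemmas are proved at the end of this subsection.

\paragraph{The algorithm {\sc List}.} Define $s\geq1$ by $n^{s-1}\leq\Kb<n^s$. Since $n\geq\Lambda^{10}$ and $\Kb\leq\Lambda^t$, we have $s<t$. Put $\eta=\Lambda^{-s}$ and $r_j=\lceil\Kb\Lambda^{5j}\rceil$.

First apply Lemma \ref{lem:compress} with $W=\cH_J$ and $r=r_s$ to every $J$ of size $s$. This gives subspaces $V_J$, to which we apply Lemma \ref{lem:head}.

Then do the following for every $H$ with $|H|<s$. Choose sets $H\subset J_s\subset\cdots\subset J_t=[t]$ with $|J_j|=j$, and set $V^{(s)}=LV_{J_s}$. For $j=s+1,\ldots,t$, with $\{i\}=J_j\setminus J_{j-1}$, consider the operator
\[
O_j=T_i\,P_{V^{(j-1)}}\quad\text{on }\cH_{J_j}.
\]
Let $W^{(j)}$ be spanned by the left singular vectors of $O_j$ with singular value at least $\eta$. Apply Lemma \ref{lem:compress} to $W^{(j)}$ with $r=r_j$, and call the result $V^{(j)}$.

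The output is the union of all the lists. Calls with the same $j$ share their batches, so $O(t\ell)\leq\ell^2$ batches are used.

\paragraph{Dimensions and errors.} By \eqref{eq:degree},
\[
\|O_j\|_F^2=\tr\big[(\tr_iT_i)P_{V^{(j-1)}}\big]\leq2t\,r_s^{1/s}\Lambda^{2s}r_{j-1}.
\]
Since $s\leq j-1$, it follows that
\[
\dim W^{(j)}\leq\eta^{-2}\|O_j\|_F^2\leq8t\,\Lambda^{4s+5j}\,\Kb^{1+1/s}\leq\Lambda^{9j}\Kb^{1+1/s}.
\]
Put $N_s=n^s$, and $N_j=\Kb^{1+1/s}$ for $j>s$. We have $N_j\leq p$, because $n^s\leq\Kb m$ and $\Kb^2\leq p$. So every call of order $j$ may take $D=\Lambda^{9j}N_j\leq p^{11}$.

Here $\kappa=p/m^2$. The terms $s$ and $s+1$ of \eqref{eq:psi} give $\kappa n^s\leq\Psi^{2s}$ and $\kappa\Kb^{1+1/s}\leq\Psi^{2s+2}$. As $\Psi\geq1$, we get for all $j\geq s$
\[
\sqrt{D(p+D)}/m\leq2\Lambda^{9j}\sqrt{\kappa N_j}\leq2\Lambda^{9j}\Psi^j .
\]
Moreover $m\geq n\vee\Kb\geq n^{s/2}\geq\Lambda^{5s}$. Since $R^2\geq\Lambda^{14}\Psi$, the right side of \eqref{eq:ca} is at most $3\Lambda^{-3j}+\Lambda^{-4s}\leq\eta^2$. For $j=t$, using $p\leq\Lambda^t$, the right side of \eqref{eq:cb} is at most $2\Lambda^{-3t}+\Lambda^{-4s}\leq\eta^2$.

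\paragraph{Existence of a witness.} Suppose that the conclusion of Lemma \ref{lem:compress} holds in every call and that no witness is listed. Then $\dist(u_J,V_J)\leq\eta$ whenever $|J|=s$. Take $H$ as in \eqref{eq:head}, and note that $\eta\leq\varepsilon$. Put $\psi_j=Lu_{J_j}$, so that $\Lambda\varepsilon\leq|\psi_j|_2\leq1$. Put $e_j=\dist(\psi_j,V^{(j)})$, so that $e_s\leq\varepsilon$.

For $j>s$ we have $\psi_j=\psi_{j-1}\otimes u^i$, and \eqref{eq:head} gives $|O_j\psi_j-\psi_j|_2\leq e_{j-1}+2\varepsilon$. The vector $O_j\psi_j$ is within $\eta$ of $W^{(j)}$. Hence
\[
\dist(\psi_j,W^{(j)})\leq e_{j-1}+3\varepsilon .
\]
The space $W^{(j)}$ lies in the range of $L$. So $\psi_j$ and $u_{J_j}$ have the same projection on any subspace of $W^{(j)}$, and \eqref{eq:ca} gives $e_j\leq e_{j-1}+4\varepsilon$.

At $j=t$ we obtain $\dist(\psi_t,W^{(t)})\leq4t\varepsilon$, while \eqref{eq:cb} gives $|P_{W^{(t)}}\psi_t|_2\leq\varepsilon$. Thus $|\psi_t|_2\leq5t\varepsilon<\Lambda\varepsilon$, a contradiction.

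\paragraph{Running time.} There are at most $2^t\leq p$ sets $J$ or $H$. Tensors of order at most $s$ are stored explicitly, since $d^s\leq np$.

For higher orders, let $\mathcal U_j\subset\cH_{J_j\setminus H}$ be the smallest subspace such that $V^{(j)}\subset\cH_H\otimes\mathcal U_j$. Its dimension is at most $d^{|H|}r_j$, which is polynomial in $p$. The projector $T_i$ acts only on the factors $H\cup\{i\}$. Hence $W^{(j)}\subset\cH_H\otimes\mathcal U_{j-1}\otimes\R^d$ and $\mathcal U_j\subset\mathcal U_{j-1}\otimes\R^d$.

We store the matrices of these last inclusions in orthonormal bases. They give, by recursion on $j$, the projection of any product vector on $\mathcal U_j$ and the compression of any product operator to $\mathcal U_j$. The construction in Lemma \ref{lem:compress} needs nothing else, apart from linear algebra in polynomial dimension. \qed

\begin{proof}[Proof of Lemma \ref{lem:compress}]
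Apply halving at level $\Lambda^j$, starting from $P_0=P_W$. At each step use the vectors $(y_b)_J$ of a new batch. Call $y$ \emph{flat} if $|P_ky_J|_2^2\leq\Lambda^jD_k$ for all $k$, and put
\[
F(y)=P_Wy_J\,\mathbf 1\{y\text{ is flat}\},\qquad\text{so that}\qquad|F(y)|_2^2\leq\Lambda^jD .
\]
From one last batch, compute
\[
\widehat M=\frac12\sum_b\big[F(y_b)F(y_b')^\top+F(y'_b)F(y_b)^\top\big].
\]
Let $V$ be spanned by the $r$ leading eigenvectors of $\widehat M$ in $W$, with $V=W$ if $\dim W\leq r$. Unless stated otherwise, expectations are conditional on everything before the last batch, and $U$ is the set of indices unread at that time.

\smallskip\noindent{\it (a) The list.} Number the elements of $J$ as $1,\ldots,j$. For each $y=y_b$ in the last batch, each $k$ and each $i\leq j$, define a positive semidefinite $d\times d$ matrix $B_i$ by
\[
z^\top B_iz=\tr\Big[P_k\big(y^1y^{1\top}\otimes\cdots\otimes y^{i-1}y^{i-1\top}\otimes zz^\top\otimes I\otimes\cdots\otimes I\big)\Big].
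\]
List $(i,B_i/\tr B_i)$ whenever $B_i\neq0$. Put $q_0=D_k$ and $q_i=y^{i\top}B_iy^i$. Then $\tr B_i=q_{i-1}$ and $q_j=|P_ky_J|_2^2$.

If $y$ is not flat, then $q_i>\Lambda q_{i-1}$ for some $k$ and $i$. The corresponding listed matrix satisfies $|y^i|_\rho^2>\Lambda$. On the other hand, each matrix listed for $(b,k,i)$ is independent of $y_b^i$. For $b\in G$, Hoeffding's inequality along its eigenvectors gives $|y_b^i-\nu^i|_\rho^2\lesssim\ell$ w.h.p. So a non-flat $y_b$ with $b\in G$ produces a witness.

Let $\pi$ be the probability that $y_b$ is not flat, for an unread $b\in G$. The last batch contains no non-flat vector from $G$ with probability at most $e^{-m_0\pi}$. We may therefore assume that $\pi\lesssim\ell/m_0$.

\smallskip\noindent{\it (b) The truncation bias.} Let $\bar f=\E F(y_b)$ for $b\in G\cap U$. For such $b$, the second moment of $(y_b)_J$ has operator norm at most $\prod_{i\in J}(1+|\nu^i|_2^2)\leq e|\nu_J|_2^2$, since $R^2\geq t$. By Cauchy--Schwarz, $|\bar f-P_W\nu_J|_2^2\leq e\pi|\nu_J|_2^2$. Hence every unit vector $v\in W$ satisfies
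\begin{equation}\label{eq:bias}
\langle v,u_J\rangle^2\leq2\langle v,\bar f\rangle^2/R^{2j}+\Lambda/m .
\end{equation}
This proves \eqref{eq:cb}.

\smallskip\noindent{\it (c) The mean of $\widehat M$.} Let $f(\xi)=\E[F(y)\mid\xi]$. By conditional independence of the two copies,
\[
M:=\E\widehat M=\beta\sum_{b\in U}\E\big[f(\xi_b)f(\xi_b)^\top\big]\succcurlyeq m_0\,\bar f\bar f^\top .
\]
Given $\xi$, the second moment of $y_J$ has operator norm at most $(1+dh^2)^j$. So $|f(\xi)|_2^2\leq(\Lambda R^2)^j$ and $\tr M\leq p(\Lambda R^2)^j$.

\smallskip\noindent{\it (d) The fluctuation of $\widehat M$.} Let $A_k$ be the mean of $\widehat A_k$ given the batches before it. By \eqref{eq:chernoff} and \eqref{eq:halving}, w.h.p.\ $\|Q_kA_kQ_k\|_{op}\lesssim\Lambda^j(p+\ell D)$.

Put $A=\beta\sum_{b\in U}\E[F(y_b)F(y_b)^\top]$. The set of unread indices only shrinks, and a flat vector passes the $k$th truncation. Hence $Q_kAQ_k\preccurlyeq Q_kA_kQ_k$, and \eqref{eq:halving} gives $\|A\|_{op}\lesssim\ell^2\Lambda^j(p+D)$.

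The matrix $\widehat M$ is a sum over $U$ of independent terms of norm at most $\Lambda^jD$. The sum of their expected squares is at most $\Lambda^jD\,A$. By \eqref{eq:bernstein}, w.h.p.
\[
\delta:=\|\widehat M-M\|_{op}\lesssim\ell^2\Lambda^j\sqrt{D(p+D)} .
\]

\smallskip\noindent{\it (e) Conclusion.} For a unit vector $v\in W$ orthogonal to $V$, Weyl's inequality gives
\[
m_0\langle v,\bar f\rangle^2\leq v^\top Mv\leq\lambda_{r+1}(M)+2\delta\leq p(\Lambda R^2)^j/r+2\delta .
\]
Insert this in \eqref{eq:bias}. Since $m_0=m/(80\ell^2)$ and $\Lambda=\ell^5$, we obtain \eqref{eq:ca}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:head}]
Let $g=2tr^{1/s}$. For $|H|=s-1,\ldots,0$ in turn, put
\[
\Theta_H=\sum_{i\notin H}\tr_iP_{V_{H\cup\{i\}}},
\]
and let $V_H$ be spanned by the eigenvectors of $\Theta_H$ with eigenvalue above $g$. Taking traces gives $\dim V_H\leq r(t/g)^{s-|H|}$. In particular $V_\emptyset=\{0\}$.

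Put $L=I-P_{V_H}$. Let $T_i$ project onto the left singular vectors of $LP_{V_{H\cup\{i\}}}$ with singular value at least $\Lambda^{-s}$. Then $T_i\preccurlyeq L$ and $T_i\preccurlyeq\Lambda^{2s}LP_{V_{H\cup\{i\}}}L$. It follows that $\tr_iT_i\preccurlyeq\Lambda^{2s}L\Theta_HL\preccurlyeq\Lambda^{2s}gI$, which is \eqref{eq:degree}.

Among the sets with $|H|<s$ and $\dist(u_H,V_H)\geq\Lambda^{-|H|}$, choose one of largest size. The empty set qualifies, so the choice is possible. The first part of \eqref{eq:head} holds by definition.

By maximality, or by hypothesis when $|H|=s-1$, the vector $u_{H\cup\{i\}}$ is within $\varepsilon$ of $V_{H\cup\{i\}}$. So $Lu_H\otimes u^i$ is within $\varepsilon$ of $LP_{V_{H\cup\{i\}}}u_{H\cup\{i\}}$. The latter vector is within $\Lambda^{-s}\leq\varepsilon$ of the range of $T_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prp:locate}}

\paragraph{Geometry of the blocks.} On each block, $\mu_b-\mu_{b'}$ has i.i.d.\ centered Gaussian entries of variance $\|\zeta_b-\zeta_{b'}\|^2/d$. Recall that $\tau^2\leq\sqrt d/\ell$. By \eqref{eq:chi}, w.h.p., for all blocks and all pairs with $\|\zeta_b-\zeta_{b'}\|\leq2\tau$,
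\begin{equation}\label{eq:geom}
\big||\mu_b-\mu_{b'}|_2^2-\|\zeta_b-\zeta_{b'}\|^2\big|\leq1,\qquad|\mu_b-\mu_{b'}|_\infty\lesssim\tau\sqrt{\ell/d}.
\end{equation}
We condition on the latent variables and assume \eqref{eq:geom}.

If $\sum_b\lambda_b=0$, then $|\sum_b\lambda_b\mu_b|_2^2=-\frac12\sum_{b,b'}\lambda_b\lambda_{b'}|\mu_b-\mu_{b'}|_2^2$, and likewise for $\zeta$. For such $\lambda$ supported on $S\cup\{a\}$, we thus have
\begin{equation}\label{eq:transfer}
\Big|\,\big|\textstyle\sum_b\lambda_b\mu_b\big|_2^2-\big\|\sum_b\lambda_b\zeta_b\big\|^2\Big|\leq|\lambda|_1^2/2 .
\end{equation}
For $S'\subset S$, let $\sigma^2_I(S')$ be the operator norm of the empirical covariance of $(\mu^I_b)_{b\in S'}$. It is the maximum of $|\sum_{b\in S'}\lambda_b\mu_b^I|_2^2$ subject to $\sum_b\lambda_b=0$ and $|\lambda|_2^2\leq1/|S'|$. By \eqref{eq:transfer}, it varies by at most $1$ from one block to another, simultaneously for all $S'$.

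\paragraph{The group of $a$ survives.} Write $G=G_{k(a)}$. In each round, the listed matrices are independent of the noise of $a$ and of $S_3$ on $I_1,\ldots,I_t$. By \eqref{eq:test}, item 4 removes no element of $G$.

In item 1, the $P_k$ are independent of $E_a^{I_0}$, so $|P_kE_a|_2^2\lesssim\ell D_k$ w.h.p. An element $b\in G$ removed there must then have $|P_kE_b|_2^2\geq\ell^3D_k/4$ for some $k$. Since $|G|\geq d\geq\ell$, \eqref{eq:opnorm} gives $\sum_{b\in G}|P_kE_b|_2^2\lesssim|G|D_k$. So at most $c|G|/\ell^2$ elements of $G$ are lost per round. In all rounds, $S'$ therefore contains at least $|G|/2\geq m/2$ elements of $G$. Consequently $|S_1|\geq m/7$ and, w.h.p., $|S_2\cap G|\geq m/10$.

\paragraph{Progress.} We show that any round with $\|\zeta_{S_1}-\zeta_a\|>\tau/16$ multiplies $|S|$ by at most $3/4$. Since $(3/4)^{4\ell}p<1$ and $S$ is never empty, this proves the proposition. We may assume $|S'|\geq|S|/2$.

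All differences $X_b-X_{b'}$ with $b,b'\in S'$ pass every truncation in item 1. By \eqref{eq:halving}, the empirical covariance of $(X_b^{I_0})_{b\in S'}$ has operator norm $\lesssim\ell^4$. By \eqref{eq:opnorm}, the noise matrix of $S$ on $I_0$ has squared norm $\lesssim|S|$. Hence $\sigma^2_{I_0}(S')\lesssim\ell^4$, and so
\begin{equation}\label{eq:spread}
\sigma_{I_i}^2(S')\lesssim\ell^4\qquad\text{for all }i .
\end{equation}

We now check the hypotheses of Proposition \ref{prp:list}, writing $\mu^i$ for $\mu^{I_i}$. W.h.p.\ the noise in $\theta^i$ has Euclidean norm at most $1$ and supremum norm $\lesssim\sqrt{\ell/m}$. With \eqref{eq:geom} and \eqref{eq:transfer}, this gives
\[
|\mu_a^i-\theta^i|_2\geq\tau/32,\qquad|\mu_b^i-\theta^i|_\infty\leq\ell h\leq\ell/2\quad\text{for }b\in S_2 .
\]
Given the split and the $\theta^i$, the signs in item 3 are independent. The mean of each is the expectation of the corresponding entry of $(X^{I_i}_b-\theta^i)/\ell$ clipped to $[-1,1]$. It differs from the entry of $(\mu^i_b-\theta^i)/\ell$ by $O(e^{-\ell^2/8})$. So we can couple the signs, w.h.p.\ without any discrepancy, with independent signs whose means are exactly $(\mu^i_b-\theta^i)/\ell$.

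Take $R=\tau/(64\ell)$. Then $R^2\geq\Lambda^{14}\Psi$ and $1+dh^2=1+\tau^2\leq\Lambda R^2$. By Proposition \ref{prp:list}, applied with the true $m$, some listed $(i,\rho)$ has
\[
|\mu_a^i-\theta^i|_\rho\geq\sqrt\Lambda/2 .
\]

Since $|S_1|\geq|S'|/4$, \eqref{eq:spread} and Cauchy--Schwarz give $|\theta^i-\mu^i_{S'}|_2\lesssim\ell^2$. By \eqref{eq:test}, any $b\in S_3$ that survives item 4 has $|\mu_b^i-\mu_a^i|_\rho\lesssim\sqrt\ell$, and therefore $|\mu_b^i-\mu^i_{S'}|^2_\rho\geq\Lambda/16$. The average of this last quantity over $S'$ is $\lesssim\ell^4$ by \eqref{eq:spread}. So at most $c|S'|/\ell$ elements of $S_3$ survive, and at least $|S'|/4$ elements are removed. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We work on the event (F1) for the first $n_0$ rows. If $c_1$ is small, the rescaled model has $1/3\leq|\Gamma|_\infty\leq1$. The scaling factor is independent of the last $n-n_0$ rows. The deviation events used below on the first $n_0$ rows are scale invariant and do not involve $\widehat\Gamma$.

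\paragraph{Step 1, and edges within groups.} Let $\delta=\mu_a-\mu_b$ on the first $n_0$ rows. The projector $\Pi_r$ is independent of $(E_a,E_b)$, and $r|\widehat\Gamma-\Gamma|_\infty\lesssim\sqrt{r\ell}$. By \eqref{eq:chi} and a Gaussian tail bound, w.h.p.\ the statistic of Step 1 differs from $|\Pi_r\delta|_2^2$ by at most $\frac12|\Pi_r\delta|_2^2+c(\sqrt{r\ell}+\ell)$. So Step 1 deletes no edge within a group, and each remaining edge satisfies
\begin{equation}\label{eq:step1}
|\Pi_r\delta|_2^2\lesssim\sqrt{r\ell}+\ell\qquad\text{for all tested }r .
\end{equation}
On either half of the rows, w.h.p.
\begin{equation}\label{eq:lowerdelta}
|\mu_a-\mu_b|_2^2\geq n\,\E(Z_{k(a)}-Z_{k(b)})^2/5 .
\end{equation}
Taking $r=n_0$, we see that each remaining edge has
\begin{equation}\label{eq:initial}
n\,\E(Z_{k(a)}-Z_{k(b)})^2\lesssim\sqrt{n\ell}.
\end{equation}

In the edge tests of Steps 2 and 3, $v$ is independent of $(E_a^I,E_b^I)$. By \eqref{eq:test}, they delete no edge within a group either, whatever the parameters. It remains to show that every edge between two groups is deleted.

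\paragraph{The case $\mathsf S\geq c_2\Psi_0$.} By (F2), PECOK returns $G^*$ in Step 3. Let now $\delta=\mu_a-\mu_b$ on the last $n-n_0$ rows. The tested vector $v$ is $\delta$ plus independent Gaussian noise of variance at most $3/m$ per entry. So w.h.p.
\[
\langle v,\delta\rangle\geq|\delta|_2^2-c\sqrt\ell\,|\delta|_2,\qquad|v|_2^2\lesssim|\delta|_2^2+n/m .
\]
By \eqref{eq:lowerdelta}, $|\delta|_2^2\gtrsim c_2(\ell+\sqrt{n\ell/m})$. For $c_2$ large, $\langle v,\delta\rangle^2/|v|_2^2>4c_0\ell$, and the edge is deleted.

\smallskip
From now on $\mathsf S\geq\ell^{80}\Psi$. If $p>m^2$, then $\Psi=\sqrt n$ and \eqref{eq:initial} already excludes all edges between groups. It also does so if $n<\ell^{50}$. We therefore assume $p\leq m^2$ and $n\geq\ell^{50}$, so that $\Psi\geq\sqrt{np}/m$. If $n>p$, then $\Psi_0\lesssim\ell\Psi$ and the previous case applies. Two cases remain.

\paragraph{The case $m<n\leq p$.} This is the spectral argument of \cite{vw,egv25}. Suppose first that $K<n_0$. On the first $n_0$ rows, write the columns other than $a,b$ as signal plus noise, $M+\mathbf E$. Let $Q$ project onto the row space of $M$, and let $\gamma=\sum_{b'\neq a,b}\Gamma_{b'b'}$. By \eqref{eq:opnorm} and \eqref{eq:wishart}, w.h.p.
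\[
\|\mathbf EQ\|_{op}\lesssim\sqrt n,\qquad\|\mathbf E\mathbf E^\top-\gamma I\|_{op}\lesssim\sqrt{np}.
\]
As $M$ has rank at most $K$, the $(K+1)$th eigenvalue of $(M+\mathbf E)(M+\mathbf E)^\top$ is at most $\gamma+c\sqrt{np}$. For a unit vector $v$ in the kernel of $\Pi_K$, expanding $|(M+\mathbf E)^\top v|_2^2$ gives
\[
|M^\top v|_2^2-c\sqrt n\,|M^\top v|_2\lesssim\sqrt{np},\qquad\text{so that}\qquad|M^\top v|_2^2\lesssim\sqrt{np}.
\]
Each group has at least $m/3$ columns in $M$. Hence $|(I-\Pi_K)(\mu_a-\mu_b)|_2^2\lesssim\sqrt{np}/m$. If $K\geq n_0$, we use $\Pi_{n_0}=I$ instead of $\Pi_K$. In both cases \eqref{eq:step1} gives
\[
|\mu_a-\mu_b|_2^2\lesssim\sqrt{K\ell}+\ell+\sqrt{np}/m\lesssim\ell\Psi,
\]
because $K\leq p/m\leq np/m^2$. By \eqref{eq:lowerdelta}, no edge between groups survives Step 1.

\paragraph{The case $n\leq m$.} We prove by induction that, at the start of the stage with parameter $\tau$, every edge has $\|\zeta_a-\zeta_b\|\leq\tau$. For the first stage this follows from \eqref{eq:initial}, since $d\sqrt{\ell/n}\leq\sqrt d\,\ell^{-3/2}$.

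If $\tau^2<d\Delta(C^*)$, all edges are already within groups. Otherwise $\tau^2\geq d\Delta(C^*)\geq\ell^{73}\Psi$, and Proposition \ref{prp:locate} applies to every $a$. Consider an edge with $\|\zeta_a-\zeta_b\|>\tau/2$, and the sets $A$ and $B$ that the proposition provides for $a$ and $b$.

Removing one index from $A$ or $B$ moves $\zeta_A$ or $\zeta_B$ by $O(\tau/m)$. W.h.p.\ the noise in the tested vector $v$ has norm $O(1)$. By \eqref{eq:transfer}, on the test block,
\[
|v-(\mu_a-\mu_b)|_2\leq\tau/8+O(1+\tau/m)\leq\tau/6,\qquad|\mu_a-\mu_b|_2\geq\tau/2-1 .
\]
Thus $\langle v,\mu_a-\mu_b\rangle/|v|_2\geq|v|_2-\tau/6\geq\tau/7$, and the edge is deleted by \eqref{eq:test}. This completes the induction.

The last stage has $\tau^2<1<d\Delta(C^*)$, so $\widehat G=G^*$. Finally, TECOP makes polynomially many calls to polynomial-time routines. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

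The notation of this proof is local. As in \cite{sw25}, we construct a function $g$ of the hidden variables that has small norm and the same correlation as $x$ with low-degree polynomials. As in \cite{cv3}, we assign terms of low order to the centers and terms of high order to the noise. We obtain $g$ by inverting an analytic map.

Averaging $f$ over the last $n-d$ coordinates, and over the permutations of $Y_3,\ldots,Y_p$, does not increase its risk. So we take $n=d$ and $f$ symmetric in $Y_3,\ldots,Y_p$. Let $q=(m-1)/(p-1)\leq1/\Kb$, so that $\E x^2=q/2$. It suffices to find $g$ with $\E g^2\lesssim q^2$ and $\E[gf]=\E[xf]$ for all such $f$, since then $\E(f-x)^2\geq\E x^2-\E g^2$.

\paragraph{A generating function.} Let $\He_\alpha$, $\alpha\in\mathbb N^d$, be the monic Hermite polynomials, and put
\[
\mathcal F=e^{\langle a,Y_1\rangle-\langle a,a\rangle/2}\;e^{\langle a',Y_2\rangle-\langle a',a'\rangle/2}\prod_{b\geq3}\Big(1+\sum_{1\leq|\alpha|\leq D}\omega_\alpha\He_\alpha(Y_b)\Big).
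\]
Give weight $1$ to the variables $a_i,a_i'$ and weight $|\alpha|$ to $\omega_\alpha$. The coefficients of the monomials of weight at most $D$ span the polynomials $f$ under consideration. So we need $\E[g\mathcal F]=\E[x\mathcal F]$ up to weight $D$.

With $u$ uniform on $\{-1,1\}^d$, define
\[
\varphi(v)=1+\sum_{|\alpha|\text{ even}}\omega_\alpha h^{|\alpha|}v^\alpha,\qquad A=\E\varphi(u)^m,\qquad B(a)=\E\big[\cosh(h\langle a,u\rangle)\varphi(u)^{m-1}\big].
\]
Since $\E\He_\alpha(v+W_1)=v^\alpha$, we find
\[
\E[x\mathcal F]=\frac q2\,B(a)B(a')A^{\Kb-2}\,\Omega,\qquad \Omega=\frac{A\;\E\big[\cosh(h\langle a+a',u\rangle)\varphi(u)^{m-2}\big]}{B(a)B(a')}.
\]

\paragraph{An orthogonal family.} Consider multi-indices $\beta$ with $|\beta|$ even and $2\leq|\beta|\leq D$. Call $\beta$ \emph{low} if $\beta\in\{0,1\}^d$ and $|\beta|<2s$, and \emph{high} if $|\beta|\geq2s$. For a class $l$, define
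\[
\begin{array}{lll}
\psi_{\beta,l}=u_l^\beta,& w_\beta=\E[u^\beta\varphi(u)^m]/A,&\text{for low }\beta,\\[3pt]
\psi_{\beta,l}=\dfrac{h^{|\beta|}}{\beta!}\displaystyle\sum_{b:\,k(b)=l}\He_\beta(W_b),\quad& w_\beta=m\,\E[\varphi(u)^{m-1}\partial^\beta\varphi(u)]/(\beta!A),\quad&\text{for high }\beta .
\end{array}
\]
Let $\gamma$ consist of $\gamma_1,\gamma_2\in\mathbb N^d$ and a multiset $\{\beta_1,\ldots,\beta_j\}$ of low or high indices. Let $\bar\gamma=\gamma_1+\gamma_2+\sum_i\beta_i$ and
\[
\mathsf m_\gamma=(ha)^{\gamma_1}(ha')^{\gamma_2}\prod_iw_{\beta_i}.
\]
For $|\bar\gamma|\leq D$, put
\[
\psi_\gamma=\frac{\mathbf 1\{k(1)\neq k(2)\}}{1-q}\,h^{|\gamma_1|+|\gamma_2|}\He_{\gamma_1}(W_1)\He_{\gamma_2}(W_2)\ \mathop{\mathrm{Avg}}_{l_1,\ldots,l_j}\prod_i\psi_{\beta_i,l_i},
\]
where the average is over distinct classes other than $k(1)$ and $k(2)$. Given $k$, the classes are independent. Using $\E[\He_\beta(W_1)\He_\alpha(v+W_1)]=\partial^\beta v^\alpha$, we get
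\begin{equation}\label{eq:psiF}
\E[\psi_\gamma\mathcal F]=B(a)B(a')A^{\Kb-2}\,\mathsf m_\gamma .
\end{equation}

Given $k$, the $\psi_{\beta,l}$ are centered and orthogonal, so the $\psi_\gamma$ are orthogonal. The hypotheses give $h^2\leq\vartheta/\sqrt d$. They also give $\E\psi_{\beta,l}^2/\Kb\leq(\vartheta/\sqrt d)^{|\beta|}$. Indeed, the left side is $1/\Kb$ for low $\beta$, and it is at most $mh^{2|\beta|}/\Kb\leq h^{2|\beta|}/\kappa$ for high $\beta$.

As $j\leq D/2\leq\Kb/2-1$, the average has at least $(\Kb/2)^j$ terms. Each is orthogonal to all but at most $j!$ of them. Therefore
\begin{equation}\label{eq:psinorm}
\E\psi_\gamma^2\leq2\,(2D\vartheta/\sqrt d)^{|\bar\gamma|}.
\end{equation}

\paragraph{Expanding $\Omega$ in the $\mathsf m_\gamma$.} Neither $\Omega$ nor $w=(w_\beta)$ changes if we multiply $\varphi$ by a nonzero constant, or if we reduce its part of degree less than $2s$ modulo $v_i^2=1$. Near the origin we may thus write $\varphi=1+z/m$, where $z(v)=\sum z_\beta v^\beta$ is supported on the low and high indices.

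For complex polynomials, put $\|z\|=\sum|z_\beta|r^{|\beta|}$ with $r=10D$. This norm is submultiplicative, and reduction modulo $v_i^2=1$ does not increase it. If $\|z\|\leq1$, then $|z(u)|\leq r^{-2}$ on the cube. So $|\varphi(u)^{m'}-1|\leq0.01$ for all $m'\leq m$, and
\[
\|w(z)\|\leq\frac{(1+1/m)^m+1.01\,(1+1/r)^D}{0.99}\leq4 .
\]
We have $w(0)=0$. The linear part of $w_\beta$ is $\E[u^\beta z(u)]$ for low $\beta$ and $\E\,\partial^\beta z(u)/\beta!$ for high $\beta$. Hence
\[
\|w'(0)-I\|\leq r^{-2}+(1+1/r)^D-1\leq1/8 .
\]
By Cauchy's estimates, $\|w'(z)-I\|\leq1/2$ on a ball whose radius $r_0\leq1$ is a numerical constant. By the contraction principle, $w$ has an analytic inverse on $\{\|w\|<r_0/2\}$, with values in that ball.

So $\Omega$ is an analytic function of $(ha,ha',w)$ on the set where $\|w\|<r_0/2$ and $h|a|_1+h|a'|_1<1/2$. There each hyperbolic cosine is within $0.13$ of $1$, and $|\Omega|\leq2$. Write $\Omega=\sum_\gamma c_\gamma\mathsf m_\gamma$.

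A monomial with $|\bar\gamma|\leq D$ involves at most $D$ variables. Set the others to zero and apply Cauchy's estimate on a polydisc, with radius $r_0/(4D)$ for $ha_i$ and $ha_i'$, and radius $r_0/(4Dr^{|\beta|})$ for $w_\beta$. This gives
\begin{equation}\label{eq:coef}
|c_\gamma|\leq2\,(40D^2/r_0)^{|\bar\gamma|}.
\end{equation}
Changing the sign of coordinate $i$ in $a$, $a'$ and $v$ leaves $\Omega$ unchanged and multiplies $\mathsf m_\gamma$ by $(-1)^{\bar\gamma_i}$. So $c_\gamma=0$ unless all entries of $\bar\gamma$ are even. There are at most $d^{N/2}(2D)^N$ such $\gamma$ with $|\bar\gamma|=N$: choose $\bar\gamma/2$, then distribute the $N$ units among at most $2D$ parts.

\paragraph{Conclusion.} Put $g=\frac q2\sum_{|\bar\gamma|\leq D}c_\gamma\psi_\gamma$. As a series in $\omega$, each $w_\beta$ has only terms of weight at least $|\beta|$. The omitted $\gamma$ thus contribute only to weights above $D$, and \eqref{eq:psiF} gives $\E[g\mathcal F]=\E[x\mathcal F]$ up to weight $D$. By orthogonality, \eqref{eq:psinorm} and \eqref{eq:coef},
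\[
\E g^2\leq2q^2\sum_{N\geq0}\big(6400\,D^6\vartheta/r_0^2\big)^N\leq4q^2 ,
\]
provided the constant $c$ in $\vartheta$ is small enough. \qed

\appendix
\section{Deviation inequalities}

Throughout, $x\geq1$.

\paragraph{Gaussian variables.} Let $g_1,\ldots,g_N$ be independent centered Gaussian variables with variances at most $1$. By \cite[Lemma 1]{lm}, with probability at least $1-2e^{-x}$,
\begin{equation}\label{eq:chi}
\Big|\sum_i(g_i^2-\E g_i^2)\Big|\leq2\sqrt{Nx}+2x .
\end{equation}
Let $\mathbf E$ be an $N\times M$ matrix with i.i.d.\ $N(0,\Sigma)$ rows, where $\Sigma\preccurlyeq I$. By \cite[Theorem II.13]{ds}, with probability at least $1-e^{-x}$,
\begin{equation}\label{eq:opnorm}
\|\mathbf E\|_{op}\leq\sqrt N+\sqrt{\operatorname{rank}\Sigma}+\sqrt{2x}.
\end{equation}
If $\Sigma$ is also diagonal, apply \eqref{eq:chi} to $\mathbf E^\top v$ for $v$ in a $1/4$-net of the unit sphere, of size at most $9^N$. This gives, with probability at least $1-2e^{-x}$,
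\begin{equation}\label{eq:wishart}
\|\mathbf E\mathbf E^\top-(\tr\Sigma)I\|_{op}\lesssim\sqrt{M(N+x)}+N+x .
\end{equation}

\paragraph{Sums of matrices.} Let $\widehat A=\sum_iB_i$, where the $B_i$ are independent symmetric $D\times D$ matrices of norm at most $b$, and let $A=\E\widehat A$. By \cite[Theorem 1.4]{tropp}, with probability at least $1-2De^{-x}$,
\begin{equation}\label{eq:bernstein}
\|\widehat A-A\|_{op}\lesssim\sqrt{x\,\big\|\textstyle\sum_i\E B_i^2\big\|_{op}}+bx .
\end{equation}
If the $B_i$ are positive semidefinite, then with probability at least $1-De^{-x}$,
\begin{equation}\label{eq:chernoff}
A\preccurlyeq2\widehat A+8bx\,I .
\end{equation}
To obtain \eqref{eq:chernoff}, add deterministic summands of norm at most $b$ with sum $8bxI$, and conjugate by $(A+8bxI)^{-1/2}$. The sum then has mean $I$ and summands of norm at most $1/(8x)$. By \cite[Theorem 1.1]{tropp}, its smallest eigenvalue is below $1/2$ with probability at most $De^{-x}$.

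\end{document}
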